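\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Gm}{\mathbf{G}_{\mathfrak m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\MUP}{\mathsf{MUP}}
\newcommand{\KU}{\mathsf{KU}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\HZ}{\mathsf{H}\mathbf{Z}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\LE}{\mathsf{LE}}
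\newcommand{\RR}{\mathsf{R}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Nm}{\mathsf{Nm}}
\newcommand{\Spec}{\mathsf{Spec}}
\newcommand{\Tot}{\mathsf{Tot}}
\newcommand{\id}{\mathsf{id}}
\DeclareMathOperator*{\colim}{colim}

\title[Snaith's theorem at every height]{Snaith's theorem, higher gerbes and Landweber exactness at every height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The motivic Snaith theorem recovers algebraic $K$-theory, a Landweber exact theory of height one, from the classifying space of line bundles.
We prove its counterpart at every height $n$ and every prime $p$.
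Over any base scheme on which $p$ is invertible, regular or not, inverting a Bott element in the $K(n)$-local suspension spectrum of $K(\Q_p/\Z_p(n),n)$ yields the homotopy fixed points of motivic Morava $E$-theory for the kernel of the determinant.
The main step is a motivic Ravenel--Wilson theorem, which supplies Chern classes for higher gerbes.
As an application with no chromatic localization, we show that the $p$-complete algebraic cobordism ring of $K(\Z(m),m+1)$ over $\C$ is the $p$-complete complex cobordism ring of $K(\Z,m+1)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Landweber exactness and Morava $E$-theory}
\label{section:main}

Snaith \cite{Snaith} obtained $\KU$ from $\Sigma^\infty_+\mathbf{CP}^\infty$ by inverting the Bott element.
After $p$-completion this can be read off in $K$-homology.
The completed $K$-homology of $\mathbf{CP}^\infty$ is the ring of continuous functions on $\Z_p$, and the Bott element is the identity function.
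Inverting it leaves the functions on $\Z_p^\times$, which form the completed $K$-homology of $\KU$.
Westerland \cite{Westerland} discovered that the same picture appears at height $n$ when $\mathbf{CP}^\infty$ is replaced by $K(\Z,n+1)$.
We begin with the topological facts behind his theorem.

Fix a prime $p$ and a height $n\geq 1$.
All spectra are $p$-local, and $q>1$ denotes a power of $p$.
Let $L$ be the $p$-local Lazard ring, $I_i=(p,v_1,\dots,v_{i-1})$ and $I=I_n$.
Write $\Lh$ for the $I$-adic completion of $L[v_n^{-1}]$ and $\FF$ for the universal formal group over it.
The Morava module of a spectrum $Y$ is the $\Lh$-module $M(Y)=\pi_0L_{K(n)}(\MUP\wedge Y)$, where $\MUP$ is periodic complex cobordism.
Let $\GG$ be the extended Morava stabilizer group.
The following results are due to Ravenel and Wilson \cite{RW}; see \cite[\S\S2--3]{HL} for all primes and \cite{Westerland}, \cite{CSY2} for the character.
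\begin{enumerate}
\item[(T1)]
For $m\geq1$, the module $L_{K(n)}(\MUP\wedge K(\Z/q,m)_+)$ is a retract of a finite free one.
The dual of $M(K(\Z/q,m)_+)$ is the ring of functions on the $q$-torsion of a $p$-divisible group $\wedge^m\FF$ of height $\binom nm$, compatibly in $q$.
For large $N$, the sum of $N$ cup products $\varphi\colon (B\Z/q)^{mN}\to K(\Z/q,m)$ is surjective on Morava modules.
\item[(T2)]
The group $\wedge^n\FF$ is of multiplicative type.
Thus $\TT=\Hom(\wedge^n\FF,\mu_{p^\infty})$ is a $\Z_p$-local system of rank one, and $M(K(\Z/q,n)_+)$ is the finite \'etale algebra of functions on $\TT/q$.
The corresponding character $\det\colon\GG\to\Z_p^\times$ extends the reduced norm, up to inversion, and so is surjective.
\end{enumerate}
These facts are usually stated for Lubin--Tate theory.
They pass to $\Lh$ because, modulo $I$, both rings are faithfully flat over the stack of formal groups of height $n$.
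We write $S\GG$ for the kernel of $\det$.
\vspace{0.1in}

From now on, schemes are quasi-compact and quasi-separated over $\Z[1/p]$.
Let $\MM=\bigoplus_i\Sigma^{2i,i}\MGL$ be periodic algebraic cobordism, an $E_\infty$-ring \cite[\S16]{BH}, and abbreviate $\pi_{j,0}$ to $\pi_j$.
Call $Y\in\SH(S)$ \emph{acyclic} if $(\MM/I)[v_n^{-1}]\wedge Y=0$.
In topology this condition defines the $K(n)$-acyclic spectra, so we call the associated Bousfield localization $(\SH_n(S),\otimes,\one)$ the $K(n)$-local category.
It does not impose \'etale descent; for instance $\KGL^\wedge_p$ is local for $n=1$.
Let $\MM_n$ be the localization of $\MM$.
Its modules in $\SH_n(S)$ are the $I$-complete $\MM[v_n^{-1}]$-modules, and we denote their $\infty$-category by $\Mod(S)$.

The motivic Landweber exact functor theorem \cite{NSO1}, \cite{NSO2} attaches to the Lubin--Tate ring $E_*$ a Tate $\MGL$-module $\LE$ representing $\MGL_{**}(-)\otimes_{\MU_*}E_*$.
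Its localization $\EE$ is motivic Morava $E$-theory.
The role of $\PP^\infty$ is played by the motivic spaces
\[
\KK_{q,m}\colon U\longmapsto\tau_{\geq0}\bigl(R\Gamma_{\et}(U,\mu_q^{\otimes m})[m]\bigr),
\qquad
\KK_m=\colim_q\KK_{q,m}.
\]
Thus $\KK_{q,1}=\B\mu_q$, while $\KK_{q,2}$ classifies gerbes.
Over a field, the norm residue theorem \cite{VBK} identifies $\KK_{q,m}$ and $\KK_m$ with the motivic Eilenberg--MacLane spaces $K(\Z/q(m),m)$ and $K(\Q_p/\Z_p(m),m)$.
Our main result is the following; the fixed point spectrum in it is constructed below.

\begin{theorem}
\label{theorem:snaith}
Let $S$ be a quasi-compact and quasi-separated scheme on which $p$ is invertible.
There are an invertible object $\one\langle\det\rangle$ of $\SH_n(S)$, a Bott element $\beta\colon\one\langle\det\rangle\to\Sigma^\infty_+\KK_n$, and an equivalence of $E_\infty$-rings
\[
\Sigma^\infty_+\KK_n[\beta^{-1}]\simeq\EE^{hS\GG}
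\]
in $\SH_n(S)$, all compatible with base change.
Over a field, $\KK_n$ may be replaced by $K(\Z(n),n+1)$.
\end{theorem}

The proof compares Morava modules, and we first describe the objects for which this is legitimate.
Let $T$ be the spectrum of a field, or of a principal ideal domain which is a localization of a number ring, with $p$ invertible.
By Hoyois \cite{Hoyois} and Spitzweck \cite{Spitzweck}, over $T$ we have $\pi_0\MM=L$ and $\pi_j\MM=0$ for $j<0$.
Since $I$ is generated by a regular sequence, the groups $\pi_0$ and $\pi_1$ of the Koszul quotients of $\MM$ are the ordinary quotients.
No $\lim^1$ term appears on completion, and therefore
\begin{equation}
\label{equation:coefficients}
\pi_0\MM_n=\Lh\quad\text{over }T.
\end{equation}
For the same reason, $\pi_0$ of a sum of copies of $\MM_n$ in $\Mod(T)$ is a completed free $\Lh$-module.
Call a module \emph{pure} if it is a retract of such a sum.
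Call $Y\in\SH_n(\Z[1/p])$ pure if $\MM_n\otimes Y$ is, and put $M(Y)=\pi_0(\MM_n\otimes Y)$.
Complex realization identifies the homotopy category of pure modules over $\Z[1/p]$ with its topological counterpart.
In particular, $M$ detects equivalences between pure objects.

We need two results, proved in Sections \ref{section:gerbes} and \ref{section:descent} respectively.

\begin{theorem}
\label{theorem:RW}
For all $m\geq1$ and all $q$, the objects $\Sigma^\infty_+\KK_{q,m}$ and $\Sigma^\infty_+\KK_m$ are pure over $\Z[1/p]$.
Realization identifies their Morava modules with those of $K(\Z/q,m)_+$ and $K(\Q_p/\Z_p,m)_+$.
The motivic spaces $\KK_{q,m}$ and $\KK_m$ are stable under arbitrary base change.
\end{theorem}

\begin{theorem}
\label{theorem:descent}
For every $S$, the canonical symmetric monoidal functor from $\SH_n(S)$ to the $\infty$-category of cartesian modules over the cosimplicial ring $\MM_n^{\otimes\bullet+1}$ is an equivalence.
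\end{theorem}

Theorem \ref{theorem:descent} gives homotopy fixed points in the manner of Devinatz and Hopkins \cite{DH}.
Over $\Z[1/p]$, the cosimplicial ring $\pi_0\MM_n^{\otimes\bullet+1}$ is the same as in topology.
Modulo $I$ it presents the stack of formal groups of height $n$ in characteristic $p$, whose finite \'etale covers are the finite continuous $\GG$-sets.
Finite \'etale algebras lift uniquely modulo $I$ over $I$-complete rings, and from $\pi_0$ to $E_\infty$-rings \cite[Theorem 7.5.0.6]{HA}.
Hence $M$ induces an anti-equivalence
\begin{equation}
\label{equation:galois}
\{\text{pure $E_\infty$-rings $R$ with $M(R)$ finite \'etale}\}\simeq\{\text{finite continuous $\GG$-sets}\}.
\end{equation}
For an open subgroup $U$, let $\EE^{hU}$ correspond to $\GG/U$.
For a closed subgroup $H$, put $\EE^{hH}=\colim_{U\supseteq H}\EE^{hU}$.
Over a general base we take the pullback.
The next lemma justifies the notation.

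\begin{lemma}
The fixed point spectrum $\EE^{h1}$ of the trivial subgroup is equivalent to $\EE$.
\end{lemma}
\begin{proof}
By Landweber exactness, $N=\MUP_0(E)$ is flat over $L$, and the homotopy presheaves of $\MM\wedge\LE$ are those of $\MM$ tensored with $N$ \cite{NSO1}.
The quotient $N/I$ is the ring of functions on the cover attached to the $\GG$-set $\GG$.
It is a countable union of faithfully flat finite \'etale extensions, hence projective over $\Lh/I$.
So the completion of $N$ is $\pi_0$ of a pure module, and the resulting map from that module to $\MM_n\otimes\EE$ is an equivalence, as one checks modulo $I$.
We obtain an equivalence $\MM_n\otimes\EE^{h1}\simeq\MM_n\otimes\EE$ respecting the coactions on $\pi_0$.
The unit $\EE\to\MM_n\otimes\EE$ has a retraction because $\LE$ is an $\MGL$-module.
On Morava modules the units of $\EE^{h1}$ and $\EE$ both induce the coaction.
The composite $\EE^{h1}\to\MM_n\otimes\EE^{h1}\simeq\MM_n\otimes\EE\to\EE$ therefore induces the identity.
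\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:snaith})]
By the last part of Theorem \ref{theorem:RW} we may work over $\Z[1/p]$.
Put $A_q=\Sigma^\infty_+\KK_{q,n}$ and $A=\colim A_q$.
By Theorem \ref{theorem:RW} and (T2), $A_q$ corresponds under (\ref{equation:galois}) to $\TT/q$.
This $\GG$-set is the disjoint union of the generators and the nongenerators.
After choosing a generator of $\TT$, the first part is $\GG/U_q$, where $U_q$ is the kernel of $\det$ modulo $q$.
The $U_q$ are cofinal among the open subgroups containing $S\GG$.
In the colimit we get a product decomposition
\[
A\simeq\RR\times A',\qquad\RR=\EE^{hS\GG}.
\]
It remains to find an invertible object with a map to $\RR$ which becomes an equivalence after extending scalars to $\RR$.
Its composite with the summand inclusion $\RR\to A$ is then a unit on $\RR$ and zero on $A'$, so it can serve as $\beta$.

The abstract group $\Z_p^\times$ acts on $\KK_n$ by multiplication, hence on $\RR$ by operations $\psi^a$.
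Over a faithfully flat extension trivializing $\TT$, the module $M(\RR)$ becomes the module of continuous functions on $\Z_p^\times$, and $(\psi^af)(t)=f(at)$.
Write $\Z_p^\times=\Delta\times(1+2p\Z_p)$ with $\Delta$ finite.
For odd $p$, let $\RR'$ be the summand of $\RR$ on which $\Delta$ acts through its inclusion in $\Z_p^\times$.
For $p=2$, let $\RR'=(\RR\otimes S^{\sigma-1})_{h\Delta}$, where $\sigma$ is the real sign representation, and map it to $\RR$ by the transfer.
Here $\Delta$ acts freely on the generators of $\TT/4$, so $M(\RR)$ has an element of trace one.
Thus $\MM_n\otimes\RR\otimes S^{\sigma-1}$ is equivariantly a retract of an induced object.
In both cases $\RR'$ is pure, and $M(\RR')$ is the submodule of functions with $f(at)=af(t)$ for $a\in\Delta$.

Put $g=1+2p$ and define $\one\langle\det\rangle$ as the fiber of $\psi^g-g\colon\RR'\to\RR'$.
Modulo $I$ and after trivializing $\TT$, this map is the difference operator on locally constant functions on $1+2p\Z_p\cong\Z_p$.
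That operator is surjective, with the constants as its kernel.
Hence $\psi^g-g$ is a split surjection on $M(\RR')$ whose kernel is an invertible $\Lh$-module.
So $\MM_n\otimes\one\langle\det\rangle$ is pure and invertible, and $\one\langle\det\rangle$ is invertible by Theorem \ref{theorem:descent}.
After trivializing $\TT$, the kernel is generated by the function $t\mapsto t$, which is a unit on $\Z_p^\times$.
It follows that $\one\langle\det\rangle\otimes\RR\to\RR$ is an equivalence.

The assertion about fields follows from Proposition \ref{proposition:integral}.
\end{proof}

The same calculation with difference operators builds the $K(n)$-local motivic sphere from one Eilenberg--MacLane space.

\begin{corollary}
If $p$ is odd and $a$ is a topological generator of $\Z_p^\times$, there is a fiber sequence in $\SH_n(S)$
\[
\one\longrightarrow\Sigma^\infty_+\KK_n[\beta^{-1}]\xrightarrow{\ \psi^a-1\ }\Sigma^\infty_+\KK_n[\beta^{-1}].
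\]
\end{corollary}
\begin{proof}
Work over $\Z[1/p]$.
Since $\psi^a$ is a ring map, the unit factors through the fiber of $\psi^a-1$.
All three terms are pure.
On locally constant functions on $\Z_p^\times$ in characteristic $p$, the operator $\psi^a-1$ is surjective with the constants as its kernel.
\end{proof}

\begin{remark}
For $n=1$ the group $S\GG$ is trivial and $\EE=\KGL^\wedge_p$.
Theorem \ref{theorem:snaith} is then the $p$-completion of the motivic Snaith theorem of Spitzweck--{\O}stv{\ae}r \cite{SO} and Gepner--Snaith \cite{GS}.
That theorem was deduced from Landweber exactness in \cite{NSO2}, and freed from $\mathbf{A}^1$-invariance in \cite{AI}.
We know of no earlier motivic version for $n\geq2$.
The topological realization of Theorem \ref{theorem:snaith} is \cite[Theorem 1.2]{Westerland} for odd $p$, and our Bott element is modeled on Westerland's.
The splitting of $A$ is that of the higher cyclotomic extensions of Carmeli--Schlank--Yanovski \cite{CSY2}.
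For $E_\infty$-structures on motivic Morava $E$-theories see also \cite{MazelGee}, and for another link between Galois cohomology and Morava motives see \cite{LS}.
\end{remark}

\begin{remark}
In contrast to the height one theorem, we do not treat bases of residue characteristic $p$.
Our transfers use that $\mu_q$ is \'etale.
A proof at the characteristic would presumably start from the work of Bachmann and Hopkins \cite{BHop} instead.
\end{remark}

Because Theorem \ref{theorem:RW} holds at all heights, it also controls cobordism before localization.
In Section \ref{section:cobordism} we deduce the following analog, for higher gerbes, of the comparison between algebraic cycles and complex cobordism that Totaro \cite{Totaro} proposed for classifying spaces of groups.
The right hand side was computed by Ravenel, Wilson and Yagita \cite{RWY}.

\begin{theorem}
\label{theorem:cobordism}
Over $\C$, for every $m\geq1$, realization induces an isomorphism
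\[
(\MGL^\wedge_p)^{2*,*}\bigl(K(\Z(m),m+1)\bigr)\cong(\MU^\wedge_p)^{2*}\bigl(K(\Z,m+1)\bigr).
\]
Moreover $(\MGL^\wedge_p)^{a,b}(K(\Z(m),m+1))=0$ for $a>2b$.
\end{theorem}

\section{Chern classes and transfers for higher gerbes}
\label{section:gerbes}

Ravenel and Wilson pass from $K(\Z/q,m)$ to $K(\Z/q,m+1)$ by the bar construction.
This induction is not available to us.
A Nisnevich bar construction is connected, whereas the components of $\KK_{q,m+1}$ over a field $F$ form the group $K^M_{m+1}(F)/q$.
What we prove instead is:
\begin{center}
after tensoring with $\MM_n$, the space $\KK_{q,m}$ is a retract of a power of $\B\mu_q$.
\end{center}
The retraction comes from a transfer along the sum of cup products, and most of this section is spent constructing such transfers.
\vspace{0.1in}

We work with Nisnevich sheaves of spaces on a sufficiently large small category of schemes.
By the equivalence between complete and torsion modules, $\Mod(T)$ is equivalent to the category of $I$-torsion $\MM[v_n^{-1}]$-modules, compatibly with pullback.
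So $\Mod(-)$ is a Nisnevich sheaf, and we extend it to all sheaves by limits.
For a $\pi$-finite space $A$, let $A_{\et}$ be the constant \'etale sheaf; the functor $A\mapsto A_{\et}$ preserves finite limits.
A sheaf over a scheme $T$ is \emph{finite of level $d$} if it is an \'etale sheaf which, \'etale locally on $T$, is constant on a $d$-truncated $\pi$-finite space.
A map of sheaves is finite of level $d$ if all its pullbacks to schemes are.
For example, $\KK_{q,m}$ is finite over $\Z[1/p]$.

\begin{lemma}
\label{lemma:smooth}
A finite sheaf $\cZ$ over $T$ is an iterated colimit of smooth $T$-schemes.
For every finite map $f$, the functor $f^*$ on $\Mod(-)$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula.
\end{lemma}
\begin{proof}
We may assume that $T$ is affine, and we use induction on the level.
In level zero $\cZ$ is a finite \'etale scheme.
In general, let $U$ be the coproduct of all smooth affine $T$-schemes equipped with a map to $\cZ$.
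We claim that $U\to\cZ$ is a Nisnevich epimorphism.

Being truncated and locally constant, $\cZ$ commutes with filtered colimits of rings, and its value on a henselian local ring is its value on the residue field.
Let $R$ be a henselian local $\cO(T)$-algebra.
Write $R$ as a quotient of a polynomial $\cO(T)$-algebra, and let $R'$ be the henselization of the latter at the preimage of the maximal ideal.
Then $\cZ(R')\simeq\cZ(R)$, and $R'$ is a filtered colimit of smooth algebras.
So every section over $R$ factors through a smooth $T$-scheme, which proves the claim.

Now $\cZ$ is the colimit of the \v{C}ech nerve of $U$.
Each map $U\times_\cZ\dots\times_\cZ U\to U\times_T\dots\times_TU$ is finite of smaller level, and the first assertion follows.
The second assertion holds for smooth $T$-schemes.
It passes to a colimit of sheaves $f_i\colon\cZ_i\to T$ through the formula $f_\sharp N=\colim f_{i\sharp}(N|_{\cZ_i})$.
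By base change, these adjoints assemble over an arbitrary target.
\end{proof}

We write $[\cZ]=f_\sharp\one$ for a finite or smooth $f\colon\cZ\to\cY$.
If $\cY$ is a scheme, this is $\MM_n\otimes\Sigma^\infty_+\cZ$.
We also put $\MM_n^0(\cY)=\pi_0\mathsf{End}(\one_\cY)$.

Lemma \ref{lemma:smooth} makes the formalism of Hopkins and Lurie \cite[\S\S4.1--4.2]{HL} available, since it only uses left adjoints along a map, its iterated diagonals and their base changes.
Equivalences are declared \emph{ambidextrous}.
If the diagonal $\delta$ of a finite map $f$ is ambidextrous, the unit $\id\to\delta_*\delta^*\simeq\delta_\sharp\delta^*$ gives a transformation
\[
f^*f_\sharp\simeq\mathrm{pr}_{1\sharp}\mathrm{pr}_2^*\longrightarrow\mathrm{pr}_{1\sharp}\delta_\sharp\delta^*\mathrm{pr}_2^*\simeq\id .
\]
Its adjoint is the norm $\Nm_f\colon f_\sharp\to f_*$, and $f$ is ambidextrous if the norm is an equivalence.
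We use the following formal properties.
\begin{enumerate}
\item[(A1)]
If $g$ and the diagonal of $f$ are ambidextrous, then $\Nm_{fg}=\Nm_f\circ f_\sharp\Nm_g$.
In particular, ambidextrous maps are closed under composition.
\item[(A2)]
If $\delta$ is ambidextrous, then $f$ is ambidextrous if and only if the pairing $f_\sharp\one\otimes f_\sharp\one\to\one$ given by the transfer along $\delta$ is perfect \cite[Proposition 5.1.8]{HL}.
So ambidexterity is stable under base change and is Nisnevich local on the target.
\end{enumerate}
Finite \'etale maps are ambidextrous, because their norm is the purity isomorphism of $\SH$ \cite[\S2.4]{CD}.

If $g\colon\cY'\to\cY$ is ambidextrous and $y\in\MM_n^0(\cY')$, the composite
\[
\one\longrightarrow g_*\one\simeq g_\sharp\one\xrightarrow{\ y\ }g_\sharp\one\longrightarrow\one
\]
is an element $\int_gy$ of $\MM_n^0(\cY)$, compatible with base change.
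We call $g$ \emph{split} if the counit $g_\sharp\one\to\one$ has a section.
This holds as soon as some $\int_gy$ is invertible.

Let $\cO=\Z[1/p,\zeta_p]\subset\C$.
A \emph{finite $p$-space} is a $\pi$-finite space whose homotopy groups are $p$-groups.
We shall prove the following motivic form of \cite[Theorem 5.2.1]{HL}.

\begin{proposition}
\label{proposition:transfers}
For every map $A\to B$ of finite $p$-spaces, $A_{\et}\to B_{\et}$ is ambidextrous over $\cO$.
\end{proposition}

The first two lemmas show that splittings can be detected in topology.
If $\cY$ is finite over $\cO$, its complex fiber is $A_{\et}$ for a $\pi$-finite space $A$.
Restricting to the points of $A$ and realizing gives a symmetric monoidal functor $\rho$ from $\Mod(\cY)$ to local systems of $K(n)$-local $\MUP$-modules on $A$.

\begin{lemma}
\label{lemma:realization}
For maps $f$ between finite sheaves over $\cO$, the functors $\rho$ commute with $f_\sharp$.
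If $f$ is ambidextrous, they carry $\int_f$ to the topological transfer.
\end{lemma}
\begin{proof}
By base change we may assume that $f$ is $A_{\et}\to\Spec(\C)$.
By Lemma \ref{lemma:smooth}, $\Mod(A_{\et})$ is generated by the objects $u_\sharp\one$, where $u\colon U\to A_{\et}$ and $U$ is a smooth scheme.
Here $u_\sharp$ exists and satisfies base change, because $u$ is the composite of its graph, which is finite, and a smooth projection.
Let $U_a$ be the fiber of $u$ over $a\in A$.
For $u_\sharp\one$, the claim is that the map $\colim_{a\in A}U_a\to U$ of Nisnevich sheaves becomes an equivalence under realization.
This map is an equivalence after \'etale sheafification, because $A_{\et}=\colim_A\ast$ in \'etale sheaves and colimits are universal.
Realization inverts such maps \cite{DI}.
Norms and transfers are built from $f_\sharp$ and base change, so the last assertion follows by induction on the level, as in \cite[\S3.2]{CSY1}.
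\end{proof}

\begin{lemma}
\label{lemma:split}
Let $g\colon\cY'\to\cY$ be an ambidextrous map of finite sheaves over $\cO$, where $\cY$ has connected stalks and a section.
Let $F$ be the fiber of the corresponding map of spaces.
If $\int_F\rho(y)$ is a unit of $\Lh$ for some $y\in\MM_n^0(\cY')$, then $g$ is split.
\end{lemma}
\begin{proof}
We show that $w=\int_gy$ is invertible.
The sheaf $\cY$ is a colimit of smooth $\cO$-schemes, and over these, equivalences are detected at points \cite[Proposition B.3]{BH}.
So it suffices to consider the value of $w$ at a field-valued point of $\cY$.
By (\ref{equation:coefficients}) this value lies in $\Lh$ and does not change when the field is enlarged.
We may thus assume that the field is separably closed, and then the point factors through the section.
Applying (\ref{equation:coefficients}) to the local rings of $\cO$, we see that $w$ has the same value at all points of the section.
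At the complex point the value is $\int_F\rho(y)$ by Lemma \ref{lemma:realization}.
\end{proof}

\begin{lemma}
\label{lemma:proper}
Let $f\colon\cZ\to T$ be finite with ambidextrous diagonal, and let $h\colon P\to T$ be smooth and proper.
Suppose that the base change of $f$ to $P$ is ambidextrous and that $\one_\cZ$ is a retract of $f^*[P]$.
Then $f$ is ambidextrous.
\end{lemma}
\begin{proof}
Let $t(N)$ be the cone of $\Nm_f$ on $N\in\Mod(\cZ)$.
Since $h_\sharp$ satisfies base change, $h^*$ commutes with $f_*$, and so $h^*t(N)=0$.
Since $[P]$ is dualizable,
\[
t(N\otimes f^*[P])\simeq t(N)\otimes[P]\simeq h_\sharp h^*t(N)=0 .
\]
Finally, $N$ is a retract of $N\otimes f^*[P]$.
\end{proof}

The retract hypothesis holds when $T$ is of finite type over $\Z[1/p]$ and $h$ is finite \'etale of degree prime to $p$.
Indeed, $\int_h1$ equals the degree at every point, so it is invertible.

\begin{lemma}
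\label{lemma:gerbe}
The module $[\B\mu_q]$ is free of rank $q^n$, and $\MM_n^0(\B\mu_q)=\Lh[[x]]/([q](x))$ over $\Z[1/p]$.
Every $\mu_p$-gerbe $f\colon\cZ\to T$ is ambidextrous.
\end{lemma}
\begin{proof}
The space $\B\mu_q$ is motivically equivalent to the complement of the zero section in the line bundle $\cO(q)$ on $\PP^\infty$ \cite[\S4.2]{MV}.
Hence $[\B\mu_q]$ is the fiber of the cap product with $[q](x)$ on $[\PP^\infty]$.
Modulo $I$ this series is a unit times $x^{q^n}$, which gives the first assertion.

Next consider the trivial gerbe over $\Z[1/p]$.
Let $\iota$ be the base point of $\B\mu_p$ and put $t=\int_\iota1$.
The projection formula gives $xt=0$, and base change gives $t(0)=p$.
These two conditions force $t=[p](x)/x$.
The diagonal is the pullback of $\iota$ along the difference map, so the pairing in (A2) is given by $t(x-_\FF y)$.
Modulo $I$ this is the product of a unit $u(x,y)$ with
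\[
(x-y)^{p^n-1}=\sum_{i+j=p^n-1}x^iy^j .
\]
The displayed element is killed by $x-y$, so we may replace $u(x,y)$ by $u(x,x)$.
The pairing is therefore perfect modulo $I$, hence perfect.

A general gerbe is, Nisnevich locally on $T$, trivialized by a finite \'etale cover.
By (A2) we may then assume that $\cZ$ carries a vector bundle $W$ of positive rank on which $\mu_p$ acts with weight one.
The bundle $\PP(W)$ descends to a Severi--Brauer scheme $P$ over $T$.
By the projective bundle theorem, $\one_\cZ$ is a retract of $f^*[P]=[\PP(W)]$.
The pullback of the gerbe to $P$ carries a line bundle of weight one, so it is Zariski locally trivial and hence ambidextrous.
Lemma \ref{lemma:proper} applies.
\end{proof}

We need one consequence of (T1).
Let $F$ be the fiber of $\varphi\colon(B\Z/q)^{mN}\to K(\Z/q,m)$, with $N$ large.
Under the topological norm equivalences, $\int_\varphi$ is the map induced by $\varphi$ on Morava modules, so it is surjective.
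The cohomology of the source is spanned by Euler classes of sums of characters.
Hence there are such representations $\xi_j$ and elements $\lambda_j\in\Lh$ with
\begin{equation}
\label{equation:degreeone}
\sum_j\lambda_j\int_Fe(\xi_j)=1 .
\end{equation}

\begin{proof}[Proof (of Proposition \ref{proposition:transfers})]
We treat $d$-truncated maps by induction on $d$; for $d\leq0$ they give finite \'etale maps.
Since $p$-groups act nilpotently on $p$-groups, the Moore--Postnikov tower refines, componentwise, to a finite covering followed by principal fibrations with fibers $K(\Z/p,j)$, $1\leq j\leq d$.
By (A1), (A2) and Lemma \ref{lemma:smooth}, it remains to treat the $K(\Z/p,d)_{\et}$-torsor attached to a class $\alpha\in H^{d+1}_{\et}(T,\Z/p)$, Nisnevich locally on a smooth $\cO$-scheme $T$.
For $d=1$ this is Lemma \ref{lemma:gerbe}, as $\Z/p\cong\mu_p$ over $\cO$.

Let $d\geq2$.
Locally on $T$, the class $\alpha$ is pulled back from the cohomology of a finite group along a torsor.
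By Lemma \ref{lemma:proper} we may pass to the cover defined by a Sylow $p$-subgroup $G$.
It is thus enough to treat a map $f\colon A\to BG$ with fiber $K=K(\Z/p,d)$.

Pulling $A$ back to the base point of $BG$ and pushing forward gives a unit map $A\to A'=(K^G)_{hG}$ over $BG$, where $G$ permutes the factors of $K^G=\prod_GK$.
On fibers it is injective on $\pi_d$, so it is $(d-1)$-truncated.
Take $\varphi\colon BV\to K$ as in (\ref{equation:degreeone}), with $q=p$, $m=d$ and $V=(\Z/p)^{dN}$.
It induces a $(d-1)$-truncated map $g'\colon B(V\wr G)\to A'$ with fiber $F^G$.
Form the cartesian square
\[
\begin{array}{ccc}
A_1&\longrightarrow&B(V\wr G)\\
{\scriptstyle g}\big\downarrow\phantom{\scriptstyle g}&&\phantom{\scriptstyle g'}\big\downarrow{\scriptstyle g'}\\
A&\longrightarrow&A'.
\end{array}
\]
The maps $g'$ and $g$ are ambidextrous by induction.
So is $fg$, which factors as $A_1\to B(V\wr G)\to BG$ and is therefore $(d-1)$-truncated.

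Each $\xi_j^{\oplus G}$ is a representation of $V\wr G$ over $\cO$.
The topological integral of its Euler class over $F^G$ is $(\int_Fe(\xi_j))^{|G|}$.
By (\ref{equation:degreeone}) these powers generate the unit ideal of $\Lh$.
Applying Lemma \ref{lemma:split} to a linear combination of these Euler classes, we find that $g'$ is split, and hence so is $g$.

We conclude with a retract argument of Carmeli, Schlank and Yanovski \cite{CSY1}.
The diagonal of $f$ is ambidextrous by induction.
By (A1), $\Nm_f$ is an equivalence on the image of $g_*$.
Since $g$ is split, every object $N$ is a retract of $g_\sharp g^*N\simeq g_*g^*N$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:RW})]
Restriction of sheaves to smooth $S$-schemes preserves colimits, so stability under base change follows from Lemma \ref{lemma:smooth}.

Consider the sum of cup products $\varphi\colon(\B\mu_q)^{mN}\to\KK_{q,m}$ for large $N$.
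The group $\Gamma=\mathrm{Gal}(\cO[\zeta_q]/\cO)$ is a $p$-group.
Over $\cO$, the map $\varphi$ is the pullback along $\Spec(\cO)\to(B\Gamma)_{\et}$ of the map of finite $p$-spaces
\[
\bigl((B\Z/q)^{mN}\bigr)_{h\Gamma}\longrightarrow K(\Z/q,m)_{h\Gamma},
\]
where $\Gamma$ acts through the cyclotomic character and its $m$th power.
It is ambidextrous by Proposition \ref{proposition:transfers}, and split by (\ref{equation:degreeone}) and Lemma \ref{lemma:split}.
Hence $[\B\mu_q]^{\otimes mN}\to[\KK_{q,m}]$ has a section over $\cO$.
The extension $\cO/\Z[1/p]$ is finite \'etale of degree prime to $p$, so the transfer provides a section over $\Z[1/p]$.
By Lemma \ref{lemma:gerbe}, $[\KK_{q,m}]$ is a retract of a finite free module.

The realization of $\KK_{q,m}$ is $K(\Z/q,m)$, as in the proof of Lemma \ref{lemma:realization}, and this identifies the Morava module.
By (T1) the maps $[\KK_{q,m}]\to[\KK_{pq,m}]$ are then split injective.
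Their colimit $[\KK_m]$ is therefore pure as well.
\end{proof}

\begin{corollary}
For every $S$, every $E\in\Mod(S)$ and every smooth $S$-scheme $U$,
\[
E^{**}(U\times\KK_{q,m})\cong E^{**}(U)\otimes_{\Lh}\cO\bigl((\wedge^m\FF)[q]\bigr).
\]
Pullback along classifying maps thus defines a natural Chern class homomorphism
\[
H^m_{\et}(U,\mu_q^{\otimes m})\longrightarrow(\wedge^m\FF)[q]\bigl(\MM_n^0(U)\bigr).
\]
For $m>n$ the space $\KK_{q,m}$ is $K(n)$-locally contractible.
\end{corollary}

For $m=1$ this is the first Chern class of the line bundle attached to a $\mu_q$-torsor.
We close the section by passing to integral coefficients.

\begin{proposition}
\label{proposition:integral}
Over a field, the Bockstein map $\KK_m\to K(\Z(m),m+1)$ becomes an equivalence after applying $\MGL/p\wedge\Sigma^\infty_+(-)$.
\end{proposition}
\begin{proof}
By base change we may assume that the field is perfect.
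Connectivity refers to Morel's homotopy $t$-structure \cite{Morel}.
Put $Y=K(\Z[1/p](m),m)$ and $H=\MGL\wedge Y_+$.
Let $J$ be the fiber of the augmentation $H\to\MGL$, and $N=J/p$.
The complex of Nisnevich sheaves $\Z(m)[m]$ is connective, so $K(\Z(m),m+1)$ is the homotopy quotient of $\KK_m$ by $Y$.
The fiber of the map in question is therefore $(\MGL\wedge\KK_{m+})\wedge_HN$, and it suffices to show that $N=0$.

We first show that the homotopy module $\underline\pi_0N$ vanishes.
It is a quotient of $\underline\pi_0\Sigma^\infty Y$.
The quotient map corresponds to a pointed map from $Y$ to a strictly $\mathbf{A}^1$-invariant sheaf, and such a map is zero if it is zero on finitely generated fields $F$.
Every element of $\pi_0Y(F)=K^M_m(F)[1/p]$ is a sum of symbols, so it comes from a power of $\Gm[1/p]=\colim(\Gm\xrightarrow{p}\Gm\xrightarrow{p}\cdots)$.
The $p$th power map acts on $\MGL\wedge\Gm$ as multiplication by $p$.
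Hence these powers have trivial reduced $\MGL/p$-homology, and $\underline\pi_0N=0$.

The Nisnevich classifying space $BY$ has connected stalks with uniquely $p$-divisible homotopy groups, so $\Sigma^\infty BY/p=0$.
Since $\MGL\wedge_H\MGL\simeq\MGL\wedge BY_+$, it follows that $\MGL\wedge_HN=0$.
Thus $J\wedge_HN\simeq N$ and $N\wedge_HN\simeq N/p$.
If $N$ is $c$-connective, then $N/p$ is $2c$-connective, and so is $N$ because $p$ acts nilpotently on it.
Starting from $c=1$, we get $N=0$.
\end{proof}

\section{Descent and the universal property of $\EE^{hS\GG}$}
\label{section:descent}

The proof of Theorem \ref{theorem:descent} adapts the argument of Hopkins and Ravenel for the smash product theorem, and the following input is theirs \cite[\S8.3]{Ravenel}.
There are an integer $s_0$ and a nonzero spectrum $F$, cut out of some $(\mathbf{CP}^N)^{\wedge k}$ by an idempotent of $\Z_{(p)}[\Sigma_k]$, such that
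\begin{equation}
\label{equation:vanishing}
\mathrm{Ext}^s_{\MUP_0\MUP}(L,\MUP_0F\otimes_LC)=0\quad\text{for }s>s_0 .
\end{equation}
Here $C$ is any comodule which, for some $i\leq n$, is $I_i$-power torsion with $v_i$ acting invertibly, where $I_0=0$ and $v_0=p$.
Applied to $(\PP^N)^{\wedge k}$, the same idempotent gives a dualizable motivic spectrum, again called $F$.
The $\MM$-module $\MM\wedge F$ is finite free and nonzero, with the same coaction as in topology.

\begin{lemma}
\label{lemma:convergence}
Let $N^\bullet$ be a cartesian module over $\MM^{\wedge\bullet+1}$ in $\SH(S)$ with $N^0/I_{n+1}=0$.
Then $\MM\wedge\Tot N^\bullet\to N^0$ is an equivalence.
\end{lemma}
\begin{proof}
The ideals $I_i$ are invariant, so their local cohomology functors act on cartesian modules.
They give a finite filtration of $N^\bullet$, which reduces us to the case where $N^0$ is $I_i$-torsion and $v_i$ acts invertibly, for some $i\leq n$.
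Smashing with $F$ commutes with $\Tot$ and is conservative on $\MM$-modules.
So we may also replace $N^\bullet$ by $F\wedge N^\bullet$.

For compact $Z$, the cosimplicial group $\Hom(Z,N^\bullet)$ is now the cobar complex of a comodule as in (\ref{equation:vanishing}).
It has no cohomology above degree $s_0$.
Let $K_s$ be the fiber of $\Tot N^\bullet\to\Tot_sN^\bullet$.
For $s\geq s_0$, the $E_2$-term of the spectral sequence computing maps from $Z$ to $K_s$ is concentrated in filtration $s+1$.
Hence $K_{s+1}\to K_s$ is zero on maps out of all compact objects.
The same is true of $\MM\wedge K_{s+1}\to\MM\wedge K_s$, because $\MM$ is a filtered colimit of dualizable objects.
Thus $\lim_s\MM\wedge K_s=0$, that is, $\MM\wedge\Tot N^\bullet\simeq\Tot(\MM\wedge N^\bullet)$.
The cosimplicial object $\MM\wedge N^\bullet\simeq N^{\bullet+1}$ is split with limit $N^0$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:descent})]
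Let $\mathcal Q$ be the category of the cartesian modules in Lemma \ref{lemma:convergence}.
Smashing with $\MM^{\wedge\bullet+1}$ and killing $I_{n+1}$-torsion defines a functor $\SH(S)\to\mathcal Q$ with right adjoint $\Tot$.
By the lemma the counit is an equivalence, so $\mathcal Q$ is a Verdier quotient of $\SH(S)$.
Local cohomology at $I$ exhibits the subcategory of $I$-torsion objects as a further Verdier quotient of $\mathcal Q$.
The kernel of the composite consists exactly of the acyclic objects, so this subcategory is equivalent to $\SH_n(S)$.
Termwise completion identifies it with the cartesian modules over $\MM_n^{\otimes\bullet+1}$.
\end{proof}

At height one, the Bott inverted projective space is universal among multiplicatively oriented theories \cite{SO}.
We can now give the corresponding statement at height $n$; compare \cite{Westerland} and \cite{BCSY} in topology.
The model for the definition is the representation ring $\Z[u]/(u^p-1)$ of $\mu_p$.

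\begin{definition}
Let $E$ be an $E_\infty$-ring in $\SH_n(S)$.
An \emph{orientation of height $n$} on $E$ is a map of $E_\infty$-monoids $u\colon\KK_n\to(\Omega^\infty E,\times)$ such that $1,u,\dots,u^{p-1}$ restrict to a basis of the $E$-module $E^{\KK_{p,n}}$.
\end{definition}

\begin{theorem}
Restriction along $\Sigma^\infty_+\KK_n\to\EE^{hS\GG}$ identifies the space of $E_\infty$-maps $\EE^{hS\GG}\to E$ with the space of orientations of height $n$ on $E$.
This space is discrete.
Its points are the trivializations of $\TT$ over $\pi_0(\MM_n\otimes E)$ whose two pullbacks to $\pi_0(\MM_n^{\otimes2}\otimes E)$ agree.
\end{theorem}
\begin{proof}
Keep the notation $A_q$ and $A$ from the proof of Theorem \ref{theorem:snaith}.
The $\MM_n$-algebra $\MM_n\otimes A_q$ is finite \'etale.
So for any $\MM_n$-algebra $E'$, the space of $E_\infty$-maps $A_q\to E'$ is the set $(\TT/q)(\pi_0E')$ \cite[\S7.5]{HA}.
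Apply this to $E'=\MM_n^{\otimes\bullet+1}\otimes E$, whose totalization is $E$, and take the limit over $q$.
We find that $E_\infty$-maps $u\colon A\to E$ form the set of sections $t$ of $\TT$ over $\pi_0(\MM_n\otimes E)$ whose two pullbacks agree.
Such a map factors through the direct factor $\EE^{hS\GG}$ exactly when $t$ is a generator, and then it does so uniquely.

By Theorem \ref{theorem:descent}, $A_p$ is dualizable, so the basis condition can be tested after tensoring with $\MM_n$.
There $E^{\KK_{p,n}}$ becomes the group algebra of $\TT/p$, and $u^i$ becomes the element $[it]$.
These elements form a basis if and only if $t$ generates $\TT/p$.
\end{proof}

In particular $\EE$ has an orientation of height $n$.
For $U$ smooth over a field, it yields a natural homomorphism $H^{n+1}(U,\Z(n))\to\EE^{0,0}(U)^\times$.
This is the height $n$ form of the map sending a line bundle to its class in $K_0$.

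\section{The algebraic cobordism of $K(\Z(m),m+1)$}
\label{section:cobordism}

In this section the base is $\C$ and $X=K(\Z(m),m+1)$.
Following an idea of Ravenel, Wilson and Yagita \cite{RWY}, we detect cobordism classes on finite skeleta by letting the height grow.

Let $R$ be $\MGL$ or $\HZ/p$.
Call an $R$-module $N$ \emph{almost finite} if for every $c$ it receives a map with $c$-connective cone from a module $N_c$ built from finitely many cells $\Sigma^{a,b}R$.
By Morel's connectivity theorem \cite{Morel}, there are no nonzero maps from $\Sigma^{a,b}R$ to a $c$-connective module when $a-b<c$.
So we may discard the cells of $N_c$ with $a-b\geq c$, after which maps out of $N_c$ lift along any map with $c$-connective cone.
This has three consequences.
Almost finite modules are closed under cones and tensor products.
A module is almost finite if it maps to almost finite modules with arbitrarily highly connective fibers.
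Finally, an almost finite module is the colimit of a sequence of modules $N_c$.

\begin{lemma}
\label{lemma:almostfinite}
The $\MGL$-module $\MGL/q\wedge X_+$ is almost finite.
\end{lemma}
\begin{proof}
By Voevodsky \cite{VEM}, $\HZ/p\wedge K(\Z(m),2m)_+$ is a sum of modules $\Sigma^{a,b}\HZ/p$ with $a\geq2b\geq0$, finitely many for each $a$.
It is therefore almost finite.
For $j\geq m+2$ the sheaf $Y=K(\Z(m),j)$ has simply connected Nisnevich stalks.
By the Eilenberg--Moore theorem on stalks, the map from $\HZ/p\wedge\Omega Y_+$ to the $s$th stage of the cobar construction on $\HZ/p\wedge Y_+$ has a fiber whose connectivity tends to infinity with $s$.
Descending induction on $j$ shows that $\HZ/p\wedge X_+$ is almost finite.

By the Hopkins--Morel isomorphism \cite{Hoyois}, $\HZ/p$ is almost finite over $\MGL$, and hence so is $\HZ/p\wedge X_+$.
The slices of $\MGL/q$ are finite extensions of shifts and twists of $\HZ/p$, and its $c$th effective cover is $c$-connective \cite{Hoyois}.
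Smashing the slice tower with $X_+$ gives the result.
\end{proof}

Let $L_p=\Z_p[a_1,a_2,\dots]$ be the Lazard ring tensored with $\Z_p$, with the $v_i$ among the generators.
It is coherent.
We now write $\Lh_n$ for $\Lh$.

\begin{lemma}
\label{lemma:detect}
The ring $\Lh_n$ is flat over $L_p$.
If $C$ is a finitely presented graded $L_p$-module, then $C\to C\otimes_{L_p}\Lh_n$ is injective for large $n$.
\end{lemma}
\begin{proof}
For large $r$, the ring $\Lh_n$ is an adic completion of a flat module over the noetherian ring $\Z_p[a_1,\dots,a_r]$.
So it is flat over these rings and over their union.
The module $C$ is extended from one of them, say for $r=r_0$.
It has a finite filtration with quotients $L_p/\mathfrak p$, where each $\mathfrak p$ is a prime contained in $(p,a_1,\dots,a_{r_0})$.
If $p^n-1>r_0$, the map $\Lh_n\to\Z/p$ sending $v_n$ to $1$ and the other generators to $0$ kills $\mathfrak p$.
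Thus $\Lh_n/\mathfrak p$ is a nonzero flat algebra over the domain $L_p/\mathfrak p$, which therefore injects into it.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:cobordism})]
Put $N=\Sigma^{-1}\MGL/q\wedge X_+$ and write $N=\colim N_c$ by Lemma \ref{lemma:almostfinite}.
For $j\geq0$ consider the graded groups of $\MGL$-linear maps
\[
C^j=\Hom(N,\Sigma^{2*+j,*}\MGL^\wedge_p)=(\MGL/q)^{2*+j,*}(X),
\qquad
C^j_c=\Hom(N_c,\Sigma^{2*+j,*}\MGL^\wedge_p).
\]
Let $D$ and $D_c$ be the topological groups corresponding to $C^0$ and $C^0_c$ under realization.
By Proposition \ref{proposition:integral}, $D=(\MU/q)^{2*}(K(\Z,m+1))$.

The slice spectral sequence gives $\pi_{**}\MGL^\wedge_p=L_p[\tau]$, where $\tau$ has bidegree $(0,-1)$ and realizes to $1$.
Hence $C^j_c$ and $D_c$ are finitely presented over $L_p$.
They are compact groups in each degree, so $C^j=\lim C^j_c$ and $D=\lim D_c$ degreewise.
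By flatness and induction on the cells,
\[
C^j_c\otimes_{L_p}\Lh_n\cong\Hom(N_c,\Sigma^j\MM_n),
\]
and likewise in topology.
On the other hand, $\MM_n\otimes\Sigma^\infty_+X$ is pure by Theorem \ref{theorem:RW} and Proposition \ref{proposition:integral}.
So for every $n$, realization is bijective on $\Hom(N,\MM_n)$, and $\Hom(N,\Sigma^j\MM_n)=0$ for $j>0$.

Let $x$ be an element of $C^j$ with $j>0$, or an element of the kernel of $C^0\to D$.
Its image in $\Hom(N,\Sigma^j\MM_n)$ is zero for all $n$.
By Lemma \ref{lemma:detect} its image in each $C^j_c$ is zero, so $x=0$.

Now let $y\in D$ be homogeneous.
Its class in the finitely presented module $\mathrm{coker}(C^0_c\to D_c)$ vanishes after tensoring with any $\Lh_n$, so it is zero by Lemma \ref{lemma:detect}.
The preimages of $y$ in the groups $C^0_c$ form a tower of nonempty compact sets.
A point of its limit is a preimage of $y$ in $C^0$.

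This proves the theorem modulo $q$.
All groups involved are profinite in each degree, so we may pass to the limit over $q$.
\end{proof}

\end{document}
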